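# Strong positive recurrence is equivalent to exponential mixing for geodesic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the geodesic flow of a negatively curved manifold with arbitrary ends, whose universal cover has bounded geometry. We prove that a bounded Hölder potential has an exponentially mixing equilibrium state if and only if it is strongly positively recurrent. We need a nondegeneracy condition on the limit set; the result covers all transitive geodesic flows, all surfaces and all locally symmetric manifolds. We deduce power savings in orbit counting and in the prime geodesic theorem.

## 1. Introduction

Let $X$ be a complete simply connected manifold with sectional curvature in $[-a^2,-1]$, such that each covariant derivative of the curvature tensor is bounded. Let $\Gamma$ be a nonelementary, discrete, torsion-free group of isometries with limit set $\Lambda$. Put $N=\Gamma\backslash X$ and let $\phi_t$ be the geodesic flow. We assume nothing about the ends or the injectivity radius of $N$, and $\Gamma$ may be infinitely generated.

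A bounded Hölder potential $F:T^1N\to\mathbb R$ is *strongly positively recurrent* (SPR) if its pressure at infinity is smaller than its pressure [ST1, GST]. For $F=0$ this is the condition $h^\infty_{\rm Gur}<h_{\rm Gur}$.

### Previous results

Florio, Schapira and Vaugon [FSV] proved that SPR $H$-flows, an axiomatic class of noncompact hyperbolic flows, have a measure of maximal entropy. Climenhaga, Thompson and Wang [CTW] proved existence and uniqueness of equilibrium states for SPR flows with expansivity and specification.

For geodesic flows, the motivating examples, existence and uniqueness are in [PPS, ST1, GST]. When the length spectrum is non-arithmetic, mixing and counting asymptotics are known without a rate [Ba, Ro, PPS, ST2].

Exponential rates are known in the following settings.

- For closed manifolds, see [Do, PS, Li, GLP]. Stoyanov's preprint [St2] treats all Gibbs measures of contact Anosov flows on compact manifolds.
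- For convex cocompact hyperbolic manifolds, see [Na, St1].
- For the measure of maximal entropy in the presence of cusps, Li and Pan [LP] treat geometrically finite hyperbolic manifolds, after [MO]. Khalil [Kh] treats geometrically finite locally symmetric spaces.

The last results rely on local symmetry and on the structure of cusps. To my knowledge, it was not known that SPR implies any rate of mixing, even for hyperbolic surfaces.

### New results

For $\zeta\in\partial X$, the geodesics issuing from $\zeta$ identify $\partial X\setminus\{\zeta\}$ with a horosphere centred at $\zeta$. Call $\Lambda$ **thick** if, for every $\zeta\in\Lambda$, no nonempty open subset of $\Lambda\setminus\{\zeta\}$ lies in a $C^2$ hypersurface of this horosphere.

**Theorem A.** *Suppose $\Lambda$ is thick. For a bounded Hölder potential $F$, the following are equivalent.*

1. *$F$ is SPR.*
2. *$F$ has an equilibrium state $m$, and for each $\alpha\in(0,1]$ there are $C,c>0$ such that, for all bounded $\alpha$-Hölder $f_1,f_2$ and all $t\ge0$,*
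$$\Big|\int f_1\cdot f_2\circ\phi_t\,dm-\int f_1\,dm\int f_2\,dm\Big|\le Ce^{-ct}\|f_1\|_\alpha\|f_2\|_\alpha .$$
3. *Statement (2) holds for functions supported in any given compact set, with constants depending on that set.*

**Theorem B.** *Suppose $\Lambda$ is thick and $F=0$ is SPR. Let $h$ be the entropy and $m$ the measure of maximal entropy. For a sufficiently large compact $K\subset N$, let $\mathcal P_K(T)$ be the set of primitive oriented closed geodesics of length at most $T$ that meet $K$. For $o\in X$ and $\alpha\in(0,1]$ there are $c_o,c>0$ such that*
$$\#\{\gamma\in\Gamma:d(o,\gamma o)\le T\}=c_oe^{hT}+O(e^{(h-c)T}),$$
$$\sum_{\mathfrak c\in\mathcal P_K(T)}\int_{\mathfrak c}f=\frac{e^{hT}}h\int f\,dm+O(\|f\|_\alpha e^{(h-c)T}),$$
$$\#\mathcal P_K(T)=\operatorname{li}(e^{hT})+O(e^{(h-c)T}).$$

**Corollary C.** *Theorems A and B hold, without assuming thickness, in each of these cases:*

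- *$\Lambda=\partial X$, which includes all geodesic flows as above that are $H$-flows;*
- *$\dim N=2$;*
- *$N$ is locally symmetric.*

An abstract $H$-flow need not be mixing, as constant-time suspensions show. For arbitrary limit sets in variable curvature and higher dimension, mixing itself is, as far as I know, open.

### Method

Section 3 uses SPR to code the boundary by independent letters with an exponential moment. Mixing then reduces to an oscillatory integral whose phase is the Gromov product. This phase is not smooth, and the dynamics is not conformal. Two new arguments address these difficulties.

- On a suitable rectangle the Gromov product equals a smooth function up to a *quadratic* error (§6).
- A determinant estimate shows that, at most times along any word, all polynomials of a given degree pull back to a compact family after normalisation (§4). This replaces bounded distortion.

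The cancellation mechanism is Dolgopyat's [Do], organised as an induction on scales as in [DJ]. As in [TZ], we need it only at a positive proportion of scales.

## 2. Preliminaries

The letters $C,c$ denote positive constants that may change from line to line.

Fix $o\in X$ and put $|\gamma|=d(o,\gamma o)$. Let $\beta_\eta$ be the Busemann function that vanishes at $o$ and decreases towards $\eta$. The function $\varrho(x,y)=e^{-(x|y)_o}$ satisfies the triangle inequality on $X\cup\partial X$ and is a metric on $\partial X$ [NS]. Put $\tau=2\log\varrho$.

Let $\gamma^\pm$ be the endpoint of the ray from $o$ through $\gamma^{\pm1}o$, so that $\varrho(\gamma o,\gamma^+)=e^{-|\gamma|}$. The cocycle $\sigma(\gamma,\eta)=\beta_\eta(\gamma^{-1}o)$ satisfies
$$\sigma(\gamma,\eta)=|\gamma|+\tau(\gamma^{-1}o,\eta),\qquad \varrho(\gamma\eta,\gamma o)=\frac{e^{-|\gamma|}}{\varrho(\gamma^{-1}o,\eta)},\tag{2.1}$$
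$$\tau(\gamma\xi,\gamma\eta)=\tau(\xi,\eta)-\sigma(\gamma,\xi)-\sigma(\gamma,\eta).\tag{2.2}$$

We use Hopf coordinates $v=(\xi,\eta,r)$, where $r=-\beta_\eta(\pi v)$. Over $B(o,R)$ they are bi-Hölder with constants $Ce^{CR}$. We also use *exponential convergence*: two geodesic segments whose endpoints are within $R$ of each other are $Ce^{CR-t}$-close in $T^1X$ at distance $t$ from their ends.

Normalise $F$ to have pressure zero, and put $W(\gamma)=\exp\int_o^{\gamma o}F$. If an equilibrium state $m$ exists, it is unique and ergodic, and the following facts hold [PPS, Chapters 3, 5, 6].

**(P1)** Its lift is $d\tilde m=\Theta(\xi,\eta)\,d\check\nu(\xi)\,d\nu(\eta)\,dr$, where $\nu,\check\nu$ are finite measures with support $\Lambda$. On $\{\varrho\ge e^{-R}\}$, the functions $\Theta^{\pm1}$ have Hölder norm at most $Ce^{CR}$.

**(P2)** We have $\log\frac{d\gamma_*\nu}{d\nu}(\gamma\eta)=\lim_{z\to\eta}\big(\int_o^zF-\int_{\gamma^{-1}o}^zF\big)$. By exponential convergence, there is $\alpha_0\in(0,1]$ such that this function has bounded $\alpha_0$-Hölder seminorm on $\{\varrho(\gamma^{-1}o,\eta)\ge c\}$, uniformly in $\gamma$.

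**(P3)** The shadow $\mathcal O_R(\gamma)=\{\eta:[o,\eta)\cap\bar B(\gamma o,R)\neq\emptyset\}$ has $\nu$-measure at most $C_RW(\gamma)$. For large $R$ its measure is at least $c_RW(\gamma)$.

Let $\Gamma_R$ be the set of $\gamma$ such that some segment from $\bar B(o,R)$ to $\bar B(\gamma o,R)$ meets $\Gamma\bar B(o,R)$ only inside these two balls. By [GST], if $F$ is SPR then $m$ exists, and for every large $R$ there is $\epsilon_0>0$ with
$$\sum_{\gamma\in\Gamma_R}W(\gamma)e^{\epsilon_0|\gamma|}<\infty.\tag{2.3}$$

Through §7, assume that $F$ is SPR and $\Lambda$ is thick. Fix $R_0$ so that (2.3) holds for $R\ge R_0$ and the vectors based in $B(o,R_0-1)$ have positive measure. Write $N_R$ for the projection of $\bar B(o,R)$ to $N$.

**Lemma 1.** *(a) $m(T^1N\setminus T^1N_R)\le Ce^{-cR}$.*

*(b) Let $k_n(\eta)=\#\{\gamma:|\gamma|\le n,\ \eta\in\mathcal O_{R_0}(\gamma)\}$. Then $\nu(k_n\le\epsilon n)\le Ce^{-cn}$ for some $\epsilon>0$.*

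*Proof.* (a) By ergodicity, almost every vector outside $N_R$ lifts to an excursion from $\bar B(o,R_0)$ to $\bar B(\gamma o,R_0)$, with $\gamma\in\Gamma_{R_0}$ and $|\gamma|\ge R-C$. By (P1) and (P3), these lifts have measure at most $C(1+|\gamma|)W(\gamma)$ for each $\gamma$. Now sum using (2.3).

(b) Almost every ray $[o,\eta)$ meets $\Gamma\bar B(o,R_0)$ at arbitrarily large times. Put $\gamma_0=e$, and let $\bar B(\gamma_{i+1}o,R_0)$ be the first ball met after the ray leaves $\bar B(\gamma_io,R_0)$. Then $g_i=\gamma_{i-1}^{-1}\gamma_i\in\Gamma_{R_0}$ and $W(\gamma_j)\le C^j\prod_{i\le j}W(g_i)$.

The first $j$ with $|\gamma_j|>n$ satisfies $j\le k_n$ and $\sum_{i\le j}|g_i|>n$. By (P3),
$$\nu(k_n\le\epsilon n)\le e^{-\epsilon_0n}\sum_{j\le\epsilon n}\Big(C\sum_{g\in\Gamma_{R_0}}W(g)e^{\epsilon_0|g|}\Big)^j .$$
This is exponentially small if $\epsilon$ is small. ∎

## 3. Coding by independent letters

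Put $r_0=e^{-R_0}/2$, so that $\operatorname{diam}\Lambda\ge2r_0$.

**Lemma 2.** *There are disjoint compact sets $C^\pm\subset\partial X$ meeting $\Lambda$, and a finite set $\Sigma\subset\Gamma$, such that every pair $(\xi,\eta)$ with $\varrho(\xi,\eta)\ge r_0$ lies in $\gamma C^-\times\gamma C^+$ for some $\gamma\in\Sigma$.*

*Proof.* Cover these pairs by finitely many products $A_i^-\times A_i^+$ of disjoint closed balls, so small that $A_i^-\cup A_i^+\not\supset\Lambda$. Choose loxodromic elements with distinct attracting points, the $i$-th having its repelling point outside $A_i^-\cup A_i^+$. High powers $\gamma_i$ of them make the sets $\gamma_i(A_i^-\cup A_i^+)$ pairwise disjoint. Take $C^\pm=\bigcup_i\gamma_iA_i^\pm$ and $\Sigma=\{\gamma_i^{-1}\}$. ∎

Choose open sets $U^\pm\supset C^\pm$ with disjoint closures, and put $\Lambda^\pm=\overline{\Lambda\cap U^\pm}$. For a large constant $L\ge5$, our alphabet is
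$$\mathcal A=\{g\in\Gamma:\ |g|\ge L,\ \ \varrho(g^\pm,\partial X\setminus U^\pm)\ge e^{-|g|/2}\}.$$
For a word $w=g_1\cdots g_n$ put $\ell(w)=\sum|g_i|$. By (2.1), for large $L$, every letter satisfies $g\overline{U^+}\subset B(g^+,Ce^{-|g|})\subset U^+$, and
$$\ell(w)/2\le\sigma(w,\eta)\le\ell(w)\qquad(\eta\in\overline{U^+}).\tag{3.1}$$
By (2.2), a word of $n$ letters is $e^{-n}$-Lipschitz on $\Lambda^+$. The same statements hold for inverses of words on $U^-$.

Let $\psi=\varrho(\cdot,\partial X\setminus U^+)$, and let $\lambda$ be the probability measure proportional to $\psi\nu$. Its support is $\Lambda^+$.

**Proposition 3.** *There is a probability $\mathsf p$ on $\mathcal A$, positive on every letter, such that $\lambda=\sum_g\mathsf p(g)\,g_*\lambda$ and $\sum_g\mathsf p(g)e^{c|g|}<\infty$ for some $c>0$.*

*Proof.* We adapt the greedy construction of [CM] and [LNP, Appendix]. By (P2) and the definition of $\mathcal A$, on $U^+$ we have
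$$\frac{dg_*\lambda}{d\lambda}\circ g=\psi e^{u_g},$$
where the $u_g$ have uniformly bounded Hölder seminorm. Also, $g^{-1}$ is $e^{|g|}$-Lipschitz on $\partial X$. Hence a suitable multiple $\theta_g=c_g\,dg_*\lambda/d\lambda$ takes values in $[0,1]$, vanishes off $gU^+$, is at least $c$ on $gC^+$, and has $\alpha_0$-Hölder seminorm at most $Ce^{\alpha_0|g|}$.

Let $\mathcal A_n=\{g\in\mathcal A:n\le|g|<n+1\}$. If $g\in\mathcal A_n$ and $\eta\in gU^+$, then $go$ is within bounded distance of the point at time $n$ on $[o,\eta)$. So these sets $gU^+$ have bounded overlap. For small $\kappa>0$ define
$$Q_0=1,\qquad Q_{n+1}=Q_n-\kappa\sum_{g\in\mathcal A_n}\Big(\inf_{gU^+}Q_n\Big)\theta_g .$$
Then $(1-C\kappa)Q_n\le Q_{n+1}\le Q_n$. We claim that
$$Q_n(\eta')-Q_n(\eta)\le\big(e^n\varrho(\eta,\eta')\big)^{\alpha_0}Q_n(\eta).$$
Indeed, assume this for $n$ and write $t=(e^n\varrho(\eta,\eta'))^{\alpha_0}$. For small $\kappa$,
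$$Q_{n+1}(\eta')-Q_{n+1}(\eta)\le(1+C\kappa)\,t\,Q_n(\eta)\le e^{\alpha_0}t\,Q_{n+1}(\eta).$$
The claim shows that $Q_n$ is comparable to its infimum on $gU^+$ for $g\in\mathcal A_n$. Hence $Q_{n+1}\le(1-c)Q_n$ on $gC^+$.

Suppose $\eta\in U^+\cap\mathcal O_{R_0}(\gamma)$ with $|\gamma|$ large. Then $\varrho(\gamma^-,\gamma^{-1}\eta)\ge r_0$. Lemma 2 gives $g\in\gamma\Sigma$ such that $\eta\in gC^+$ and $g^-$ is $Ce^{-|g|}$-close to $C^-$. By (2.1), $g^+$ is $Ce^{-|g|}$-close to $\eta$. So $g\in\mathcal A$ as soon as $|\gamma|\ge C+2|\log\psi(\eta)|$. Only boundedly many such $\gamma$ give the same level $\lfloor|g|\rfloor$. Therefore
$$Q_{n+C}(\eta)\le C\psi(\eta)^{-C}e^{-ck_n(\eta)}.$$

Since $\lambda(\psi\le t)\le Ct$, Lemma 1(b) gives $\int Q_n\,d\lambda\le Ce^{-cn}$. Put $\mathsf p(g)=\kappa c_g\inf_{gU^+}Q_n$ for $g\in\mathcal A_n$. Then $\lambda=\sum_{|g|<n}\mathsf p(g)g_*\lambda+Q_n\lambda$, which proves the proposition. ∎

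Let $x=(x_i)$ and $y=(y_j)$ be independent sequences of independent letters of law $\mathsf p$. Put
$$\xi(x)=\lim x_1^{-1}\cdots x_n^{-1}\Lambda^-,\qquad \eta(y)=\lim y_1\cdots y_n\Lambda^+ .$$
Then $\eta(y)$ has law $\lambda$. Fix $C_1$ such that, for all $n$,
$$\mathbb P(|y_1|+\dots+|y_n|>C_1n)\le e^{-n}.\tag{3.2}$$
The abbreviation *w.h.p.* means "with probability at least $1-Ce^{-cn}$".

A *cylinder* prescribes finitely many initial letters, and its *children* prescribe one more. A *tile of type $(i,j)$* is a product $T=I\times J$ of an $x$-cylinder with $i$ letters and a $y$-cylinder with $j$ letters. A *marking* of a family $\mathcal T$ of tiles assigns to each $T\in\mathcal T$ a product $T^*=I^*\times J^*$ of children, whose new letters lie in a fixed finite set $\mathcal A'$.

We use Chernoff's bound in the following form. Suppose trials are chosen on the basis of the past, and each succeeds with conditional probability at least $p_0$. Then the probability of at least $k$ trials and fewer than $p_0k/2$ successes is at most $e^{-p_0k/8}$.

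**Lemma 4.** *Let $\mathcal T$ be a marked family. Suppose each point lies in at most $Q$ of its tiles with given $i$, and in at most $Q$ with given $j$. Let $Z$ and $Z^*$ count the $T\in\mathcal T$ with $(x,y)\in T$ and $(x,y)\in T^*$, respectively. Then*
$$\mathbb P(Z\ge k,\ Z^*<ck)\le2e^{-ck},\qquad c=c(Q,\mathcal A')>0.$$

*Proof.* Fix $y$ and reveal $x$ letter by letter. Whenever some tile of $\mathcal T$ of type $(i,\cdot)$ contains $(x,y)$, take the one with least $j$ and test whether $x\in I^*$. If $Z\ge k$, then outside probability $e^{-ck}$ at least $ck$ tiles satisfy $(x,y)\in I^*\times J$.

Now fix $x$ and reveal $y$. Apply the same argument to the tiles with $x\in I^*$, testing whether $y\in J^*$. ∎

## 4. Smooth coordinates

A family of maps is *uniformly smooth* if, for each $k\ge1$, its derivatives of order $k$ are uniformly bounded.

**Lemma 5.** *The distance function on $\{d\ge1\}$ and the Busemann functions are uniformly smooth. So are the maps that move each point a distance $t\ge2$ towards $\zeta\in\partial X$.*

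*Proof.* Divide a geodesic segment at points $p_0,\dots,p_n$ into equal pieces of length between $1/4$ and $1/2$. Consider
$$\mathcal E=\sum_i d(\exp_{p_i}z_i,\exp_{p_{i+1}}z_{i+1}),$$
with $z_1,\dots,z_{n-1}$ normal to the segment. Its Hessian in these variables at $0$ is the index form on broken Jacobi fields. It is block tridiagonal, bounded, and uniformly positive definite. By the Neumann series, the entries of its inverse decay exponentially off the diagonal. So the inverse is uniformly bounded on $\ell^\infty$.

Differentiate the equations $\partial_{z_i}\mathcal E=0$ repeatedly. By induction on the order, all derivatives at $0$ of the solutions $z_i$ with respect to $(z_0,z_n)$ are uniformly bounded. The gradient of the distance is a uniformly smooth function of $z_0,z_1,z_{n-1},z_n$, which proves the first assertion.

The point at distance $t$ from one endpoint is a uniformly smooth function of two nearby $z_i$ and their distance from that endpoint. Letting the other endpoint tend to $\zeta$ proves the remaining assertions. ∎

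Let $\mathcal H_\zeta=\{\beta_\zeta=1\}$. By convexity, each ray from $o$ other than $[o,\zeta)$ crosses $\mathcal H_\zeta$ once, transversally. Stereographic projection of $T^1_oX$ from the direction of $\zeta$ therefore gives a diffeomorphism $\iota_\zeta:\mathbb R^{\dim X-1}\to\mathcal H_\zeta$. We choose it continuously in $\zeta\in\Lambda^-\cup\Lambda^+$. These maps and their inverses are uniformly smooth on bounded sets.

Let $q_\zeta(\eta)$ be the coordinate of the point $(\zeta,\eta)\cap\mathcal H_\zeta$. For $\zeta\in\Lambda^\mp$ put $K_\zeta=q_\zeta(\Lambda^\pm)$. These sets form a compact family in the Hausdorff metric. Fix a closed ball $\mathbb B=\bar B(0,\rho)$ such that every $K_\zeta\subset\frac12\mathbb B$. It does not depend on $L$.

For $\zeta\in\Lambda^-$ and a word $w$ of $n\ge1$ letters, put $f_{\zeta,w}=q_\zeta\circ w\circ q_{w^{-1}\zeta}^{-1}$. In the charts, this map moves $w\mathcal H_{w^{-1}\zeta}$ onto $\mathcal H_\zeta$, through a distance $\sigma(w^{-1},\zeta)$. If $L$ is large, (3.1) and Jacobi field comparison show that $f=f_{\zeta,w}$ maps $\mathbb B$ into itself and satisfies there
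$$e^{-2a\ell(w)}|v|\le|Df\,v|\le e^{-\ell(w)/3}|v|,\qquad \|D^kf\|\le C_ke^{-n}\quad(k\ge1).\tag{4.1}$$
The last bound follows by interpolating between the bound on $Df$ and Lemma 5. Everything has a mirror version with $\zeta\in\Lambda^+$ and inverted letters.

Given $\zeta^\pm\in\Lambda^\pm$, put $q(x)=q_{\zeta^+}(\xi(x))$ and $q'(y)=q_{\zeta^-}(\eta(y))$. For a $y$-cylinder $J$ with word $w$, put $f_J=f_{\zeta^-,w}$ and $K_J=K_{w^{-1}\zeta^-}$. Thus $q'(J)\subset f_J(K_J)$. Define $f_I$ and $K_I$ symmetrically. All constants below are independent of $\zeta^\pm$.

We use two properties of these sets.

**(T)** If $G\in C^2(\mathbb B)$ is locally constant on $K_\zeta$, then $\nabla G=0$ on $K_\zeta$.

This follows from thickness, since $\Lambda^\pm$ is the closure of an open subset of $\Lambda$.

**(S)** For each $\varepsilon>0$ there is a finite set of letters $g$, all with $e^{-|g|/3}\le\varepsilon$, with the following property. For every cylinder $J$ and every $z\in K_J$, one of the corresponding children $Jg$ *lies within $\varepsilon$ of $z$*, meaning that $f_J^{-1}f_{Jg}(\mathbb B)\subset B(z,\varepsilon)$.

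Indeed, loxodromic fixed point pairs in $U^-\times U^+$ are dense in $\Lambda^-\times\Lambda^+$, and high powers of these elements are letters. Compactness gives the finite set.

Call $J$ *$(r,A)$-tame* if every polynomial $P$ of degree at most $r$ satisfies
$$\max_{1\le l\le4}\ \sup_{\mathbb B}\|D^l(P\circ f_J)\|\le A\sup_{K_J}|\nabla(P\circ f_J)|.$$

**Lemma 6.** *For all $r$ and $\epsilon>0$ there is $A$ such that, for every word $w$, all but at most $\epsilon\ell(w)+A$ of its prefixes are $(r,A)$-tame.*

*Proof.* Let $k\ge4$, to be chosen later. For a function $G$ on $\mathbb B$ put
$$S(G)=\max_{1\le l\le k}\sup_{\mathbb B}\|D^lG\|,\qquad M(G)=\sup_{\mathbb B}|\nabla G|,\qquad Y(G)=\sup_{K_\zeta}|\nabla G|.$$

*A Lasota–Yorke inequality.* For every $\varepsilon>0$,
$$\max_{1\le l\le k-2}\ \sup_{K_\zeta}\|D^lG\|\le\varepsilon S(G)+C_{k,\varepsilon}Y(G).\tag{4.2}$$
Otherwise Arzelà–Ascoli gives $G\in C^{k-1}$ whose gradient vanishes on some $K_\zeta$, while some derivative of order between $1$ and $k-2$ does not. This contradicts (T), applied repeatedly. Similarly, $S(P)\le CY(P)$ for polynomials of degree at most $r$.

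Let $f=f_{\zeta,u}$, where the word $u$ has $t$ letters. The chain rule and (4.1) give
$$S(G\circ f)\le C_k\sum_{l=1}^ke^{-lt}\sup_{f(\mathbb B)}\|D^lG\|.$$
The set $f(\mathbb B)$ lies within $Ce^{-t}$ of a point of $K_\zeta$. Taylor expansion at that point and (4.2) give
$$S(G\circ f)\le C_ke^{-(k-1)t}S(G)+C_{k,t}Y(G).$$

Fix $t$ with $C_k\le e^t$. Let $S_j,M_j,Y_j$ be the three seminorms of $P\circ f_J$, where $J$ is the $j$-th prefix of $w$ and $Y_j$ is taken on $K_J$. Both $M_j$ and $Y_j$ are nonincreasing in $j$. Iterating the last inequality,
$$Y_j\le M_j\le S_j\le C_{k,r}\sum_{i=0}^je^{-(k-2)(j-i)}Y_i.\tag{4.3}$$

*A determinant estimate.* The $M_j$ are norms on the space of polynomials of degree at most $r$ modulo constants. Let $d_r$ be its dimension, and put
$$a_j=\log\sup_P\frac{M_j(P)}{M_{j+1}(P)}\ge0,\qquad V_j=\max\{|\det(P_1,\dots,P_{d_r})|:M_j(P_i)\le1\}.$$
Take a basis attaining $V_j$, and take $P$ with $M_{j+1}(P)=1$ and $M_j(P)=e^{a_j}$. Some coordinate of $P$ in this basis has modulus at least $e^{a_j}/d_r$. Replacing that basis vector by $P$ gives $V_{j+1}\ge e^{a_j}V_j/d_r$.

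Let $n$ be the number of letters of $w$. By (4.1), $f_{\zeta,w}(\mathbb B)$ contains a ball of radius $\rho e^{-2a\ell(w)}$. Hence $M_n\ge e^{-C_r\ell(w)}M_0$, and so $V_n\le e^{d_rC_r\ell(w)}V_0$. We conclude that
$$\sum_{j<n}a_j\le C_r'\,\ell(w),\qquad\text{with $C_r'$ independent of $k$.}$$

*Conclusion.* Call $j'\le n$ *slow* if $\sum_{i\le l<j'}a_l\le(k-3)(j'-i)$ for all $i<j'$. The other times are covered by disjoint intervals $(i,j']$ on which this inequality fails. So there are at most $C_r'\ell(w)/(k-3)$ of them. Choose $k$ to make this at most $\epsilon\ell(w)$.

Let $j'$ be slow and $j=j'-t_0\ge0$. Then $M_i\le e^{(k-3)(j'-i)}M_{j'}$ for all $i\le j'$ and all $P$. Apply (4.3) at $j'$ and split the sum at $j$:
$$M_{j'}\le Ce^{-t_0}M_{j'}+CY_j .$$
For a large fixed $t_0$, this gives $M_{j'}\le CY_j$. Now (4.3) at $j$ gives $S_j\le CM_{j'}\le CY_j$. So the $j$-th prefix is tame. ∎

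**Lemma 7.** *Fix $\epsilon,C_0>0$ and a uniformly smooth family of functions $G$ on $\mathbb B^2$. If $G\ge e^{-C_0n}$, then w.h.p. $G/G(q(x),q'(y))\in[1/2,2]$ on the ball of radius $e^{-\epsilon n}$ about $(q(x),q'(y))$.*

*Proof.* We first show that a uniformly smooth function $G$ on $\mathbb B$, of any sign, satisfies w.h.p.
$$|\nabla G(q'(y))|\le e^{\epsilon n/2}\big(|G(q'(y))|+e^{-C_0n}\big).\tag{4.4}$$

Condition on the first $n_0=\lfloor\kappa n\rfloor$ letters, where $4aC_1\kappa<\epsilon/2$. On this cylinder, $G$ is $e^{-2C_0n}$-close in $C^1$ to a Taylor polynomial $P$ of degree $r=r(\kappa,C_0)$. We may assume $P$ is nonconstant. By (3.2) and Lemma 6, w.h.p. at least $n_0/2$ prefixes $J$ with between $n_0$ and $2n_0$ letters are $(r,A)$-tame.

For such $J$, compactness and (T) show that the oscillation of $P\circ f_J$ on $K_J$ is at least $c\sup_{\mathbb B}|\nabla(P\circ f_J)|$. By (S), some child of $J$, with letter in a fixed finite set, satisfies
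$$|P(q'(y))|\ge c\sup_{\mathbb B}|\nabla(P\circ f_J)|$$
at all its points $y$. By Chernoff's bound, w.h.p. $y$ enters one of these children. Then (4.1) gives $|\nabla P|\le Ce^{4aC_1n_0}|P|$ at $q'(y)$. This proves (4.4).

Now apply (4.4), in each variable separately, to all partial derivatives of $G$ of order less than $r'$, where $\epsilon r'>C_0$. W.h.p. we get $\|D^lG\|\le Ce^{l\epsilon n/2}G$ at $(q(x),q'(y))$ for all $l\le r'$. Taylor's formula finishes the proof. ∎

## 5. Oscillatory integrals with a smooth phase

Write $\partial\partial'E$ for the mixed Hessian of a function $E(z,z')$ on $\mathbb B^2$.

**Proposition 8.** *Fix a uniformly smooth family of real functions $E$ on $\mathbb B^2$. If $b\ge1$ and $\|\partial\partial'E\|\ge b^{-4/5}$ everywhere, then for all measurable $u,v$ with $|u|,|v|\le1$,*
$$\big|\mathbb E\,u(x)v(y)e^{ibE(q(x),q'(y))}\big|\le Cb^{-c}.$$

*Proof.* Assume $b$ is large and put $n=\lfloor\log b\rfloor$. For a tile $T=I\times J$ define
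$$\Phi_T=bE\circ(f_I\times f_J),\quad H_T=\partial\partial'\Phi_T,\quad s(T)=\max_{K_I\times K_J}\|H_T\|,\quad \bar s(T)=\max_{\mathbb B^2}\|H_T\|.$$
Adding a letter $g$ to $I$ or $J$ multiplies $s$ and $\bar s$ by at most $e^{-|g|/3}\le1/4$.

For constants $A'$ and $S$ chosen below, call $T$ *regular* if $\|H_T\|_{C^3}\le2A's(T)$. Call it *active* if it is regular and $S^{-1}\le s(T)\le S$.

**Step 1. W.h.p. $(x,y)$ lies in at least $cn$ active tiles.**

Let $T$ be the tile of type $(i,j)$ containing $(x,y)$, and let $\mu(i,j)$ be the value of $\log\|H_T\|$ at $(f_I^{-1}q(x),f_J^{-1}q'(y))$. Thus $e^{\mu(i,j)}\le s(T)$ and $n/5\le\mu(0,0)\le n+C$. By (4.1), adding a letter $g$ decreases $\mu$ by an amount in $[1,2a|g|]$.

Fix $\kappa>0$ with $8aC_1\kappa<1/5$, and put $n_0=\lfloor\kappa n\rfloor$. W.h.p. $\mu(2n_0,2n_0)>0$.

*Tame tiles are regular.* On each tile of type $(n_0,n_0)$, the function $bE$ is $b^{-1}$-close in $C^5$ to a polynomial of degree $r=r(\kappa)$. Suppose $I$ and $J$ are $(r,A)$-tame and have at least $n_0$ letters. Apply tameness first in $z'$, with $z\in K_I$ fixed, and then in $z$. This gives
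$$\|H_T\|_{C^3}\le A'(s(T)+b^{-1}),\qquad A'=A'(A).$$
Such a tile is therefore regular if $s(T)\ge1/b$.

*Good blocks.* Cut the first $2n$ letters of $x$ and of $y$ into blocks of $k$ letters. Call a block *bad* if its total length $\sum|g|$ exceeds $C_2k$, or if more than $k/4$ of the prefixes ending in it are not tame. Put $\epsilon=\kappa/(16a)$. We claim that $C_2$ and $A$ can be chosen, independently of $k$, so that w.h.p. the bad blocks of each sequence have total length at most $\epsilon n$.

Indeed, by the exponential moment there is $C_3$ such that w.h.p. the letters with $|g|>C_3$ have total length at most $\epsilon n/2$. By (3.2) and Lemma 6, for large $C_2$ and $A$ the bad blocks contain w.h.p. at most $\epsilon n/(2C_3)$ letters. This proves the claim.

*Blocks near the level $\mu=0$.* Consider the block numbers $i'$ with $n_0\le(i'-1)k<i'k\le2n_0$. There are at least $\kappa n/(2k)$ of them. For each, let $j'(i')$ be the least $j'$ with $\mu(i'k,j'k)<0$. Then $2n_0<j'k\le2n$, and $j'(i')$ is nonincreasing.

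If block $j'$ of $y$ has length $l$, then every $i'$ mapped to it satisfies $-2al\le\mu(i'k,j'k)<0$. Since $\mu$ drops by at least $k$ from one $i'$ to the next, there are at most $3al/k$ such $i'$. Hence at most $4a\epsilon n/k=\kappa n/(4k)$ of the pairs $(i',j'(i'))$ contain a bad block.

Keep one of the remaining pairs for each value of $j'$. This gives a set $\mathcal D$ of at least $c_1n/k$ pairs of good blocks, with $c_1$ independent of $k$. It is the graph of a strictly decreasing map.

On the $k\times k$ square belonging to such a pair, $|\mu|\le4aC_2k$. At least $k/2$ positions on its diagonal have both prefixes tame. Let $\mathcal T_{\mathcal D}$ be the family of all regular tiles whose type lies on one of these diagonals. We have shown that w.h.p. there is a set $\mathcal D$ such that $(x,y)$ lies in at least $c_1n/2$ tiles of $\mathcal T_{\mathcal D}$, and $|\mu|\le4aC_2k$ on its diagonals.

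*Bounding $s$ from above.* Use (S) to mark each regular tile $T$ near a point of $K_I\times K_J$ where $\|H_T\|$ is maximal. We can arrange that $e^{\mu(i,j)}\ge s(T)/2$ on $T^*$, using a finite set of letters that depends only on $A'$.

For each fixed $\mathcal D$, Lemma 4 applies to $\mathcal T_{\mathcal D}$ with $Q=1$. Its failure probability is $2e^{-c_2n}$, with $c_2$ independent of $k$. A decreasing graph is determined by its two projections, so there are at most $16^{n/k}$ possible sets $\mathcal D$. Fix $k$ so large that the union bound is still exponentially small.

Then w.h.p. $(x,y)$ lies in $cn$ regular tiles satisfying $e^{\mu}\le s(T)\le2e^{\mu}$ and $|\mu|\le4aC_2k$. These tiles are active for $S=2e^{4aC_2k}$.

**Step 2. Active tiles are nonresonant.**

There is $c_3>0$ such that every active tile has points $z_1,z_2\in K_I$ and $z_1',z_2'\in K_J$ for which
$$\Delta=\Phi_T(z_1,z_1')-\Phi_T(z_1,z_2')-\Phi_T(z_2,z_1')+\Phi_T(z_2,z_2')$$
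is at distance at least $c_3$ from $2\pi\mathbb Z$.

To see this, subtract from $\Phi_T$ a function of $z$ and a function of $z'$, so that it vanishes when $z=0$ or $z'=0$. The resulting functions are bounded in $C^4$. If the assertion failed, some limit $\Phi\in C^3$ would have all its values $\Delta$ in $2\pi\mathbb Z$ on a limit set $K\times K'$, while $\partial\partial'\Phi\neq0$ somewhere on that set.

Then $\Phi(z_1,\cdot)-\Phi(z_2,\cdot)$ is locally constant on $K'$. By (T), $\partial'\Phi(\cdot,z')$ is constant on $K$ for each $z'\in K'$. By (T) again, $\partial\partial'\Phi=0$ on $K\times K'$, a contradiction.

**Step 3. Cancellation.**

For $z\in\mathbb B$ define
$$\mathcal F_J(z)=\mathbb E\,1_J(y)v(y)e^{ibE(z,q'(y))},\qquad \mathcal F_{I,J}(z)=e^{-i\Phi_{I\times J}(z,0)}\mathcal F_J(f_Iz).$$
We shall choose a constant $\delta\in(0,1/2)$ and a new marking of the active tiles, depending on $v$. Let $Z_{I,J}(y)$ count the active tiles $T=I_T\times J_T$ with $I\subset I_T^*$, $J_T\subset J$ and $y\in J_T^*$. Put
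$$\mathcal G(I,J)=\mathbb E\,1_J(y)(1-\delta)^{Z_{I,J}(y)}.$$
This depends only on the marks of tiles for which $I_T$ has fewer letters than $I$. We prove that, on $\mathbb B$,
$$|\mathcal F_{I,J}|\le\mathcal G(I,J),\qquad|\nabla\mathcal F_{I,J}|\le4\rho\,\bar s(I\times J)\,\mathcal G(I,J).\tag{5.1}$$

The marking will have the following property. Each active $T=I\times J$ has two distinct children $J_1,J_2$ of $J$, one of which is $J^*$, such that $\bar s<1/S$ for the tiles $I^*\times J$, $I\times J_1$ and $I\times J_2$, and
$$|\mathcal F_{J_1}+\mathcal F_{J_2}|\le\mathcal G(I,J_1)+\mathcal G(I,J_2)-\delta\,\mathcal G(I,J^*)\quad\text{on }f_{I^*}(\mathbb B).\tag{5.2}$$

We argue by induction on the number of letters of $I$. We first prove (5.1) for $I$ and all $J$, and then mark the active tiles with first factor $I$.

*Proof of (5.1).* If $J$ has at least $2n$ letters, no active tile has $J_T\subset J$. Then $\mathcal G(I,J)=\mathbb P(J)$ and (5.1) is immediate. We now use downward induction on the number of letters of $J$. We have
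$$\mathcal F_{I,J}=\sum_ge^{i\theta_g}\mathcal F_{I,Jg},\qquad \theta_g(z)=\Phi_{I\times J}(z,f_J^{-1}f_{Jg}(0))-\Phi_{I\times J}(z,0),$$
and $|\nabla\theta_g|\le\rho\,\bar s(I\times J)$.

At most one active $T$ has $J_T=J$ and $I\subset I_T^*$, because $I_T^*\times J$ contains no active tile. Hence
$$\mathcal G(I,J)=\sum_g\mathcal G(I,Jg)-\delta\,\mathcal G(I,J_T^*),$$
where the last term is absent if there is no such $T$. In particular $\sum_g\mathcal G(I,Jg)\le2\mathcal G(I,J)$. Since $\bar s(I\times Jg)\le\bar s(I\times J)/4$, the gradient bound follows.

If there is no such $T$, the first bound in (5.1) is the triangle inequality. If there is one, then $\mathcal G(I,J_l)=\mathcal G(I_T,J_l)$ for $l=1,2$, because $I_T\times J_l$ contains no active tile. Apply (5.2) for $T$ to these two children, and the triangle inequality to the others. This proves (5.1).

*Marking an active tile $I\times J$.* Take the four points of Step 2 and a small fixed $\varepsilon$. By (S), choose children $I_1,I_2,J_1,J_2$ lying within $\varepsilon$ of them. For small $\varepsilon$ we have $J_1\ne J_2$, and the required bounds on $\bar s$ hold.

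Put $\mathcal G_l=\mathcal G(I,J_l)$, and let $\theta_l$ be the phase above belonging to $J_l$. By (5.1), $\mathcal F_{I,J_l}=\mathcal G_l(\omega_l+O(\varepsilon))$ on $\mathbb B$, for constants $\omega_l$ with $|\omega_l|\le1$.

If some $|\omega_l|\le1/2$, then (5.2) holds with $J^*=J_l$ and $I^*=I_1$.

Otherwise, note that
$$(\theta_1-\theta_2)(z_1)-(\theta_1-\theta_2)(z_2)=\Delta+O(\varepsilon).$$
So on the $\varepsilon$-ball about one of $z_1,z_2$, the two numbers $e^{i\theta_l}\mathcal F_{I,J_l}$ make an angle of at least $c_3/4$. Their moduli lie in $[\mathcal G_l/4,\mathcal G_l]$. Hence their sum has modulus at most $\mathcal G_1+\mathcal G_2-\delta\min_l\mathcal G_l$, with $\delta=\delta(c_3)$. Take $I^*$ to be the child near that point, and $J^*$ the child with smaller $\mathcal G_l$. This gives (5.2) and closes the induction.

Finally, apply (5.1) with $J$ the whole space and $I$ the cylinder of the first $2n$ letters of $x$. It bounds the expectation in the proposition by $\mathbb E(1-\delta)^{Z^*}$, where $Z^*$ counts the active tiles with $(x,y)\in T^*$. Lemma 4 applies to the active tiles with $Q=2\log S+1$. By Step 1, $Z^*\ge cn$ w.h.p., and the proposition follows. ∎

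## 6. The Gromov product as a phase

**Proposition 9.** *For $|b|\ge1$ and measurable $u,v$ with $|u|,|v|\le1$,*
$$\big|\mathbb E\,u(x)v(y)e^{ib\tau(\xi(x),\eta(y))}\big|\le C|b|^{-c}.$$

*Proof.* We may assume $b$ is large and positive.

For $d(p,p')\ge1$, let $M(p,p')$ be the norm of the mixed Hessian of the distance. Up to sign, this Hessian is the derivative in $p'$ of the direction from $p$ to $p'$. It vanishes along the geodesic. On the normal space it sends $\mathcal J(d(p,p'))$ to $\mathcal J'(0)$, for Jacobi fields $\mathcal J$ vanishing at $p$.

By comparison, $M\asymp1$ at distance $1$, and
$$\text{extending $[p,p']$ by a length $t$ at either end multiplies $M$ by a factor in $[e^{-2at},e^{-t}]$.}\tag{6.1}$$

Let $T_n$ be the tile of type $(n,n)$ containing $(x,y)$. Put $w_n=x_1^{-1}\cdots x_n^{-1}$ and $w_n'=y_1\cdots y_n$, and let $\ell_n$ be the total length of these $2n$ letters. Every geodesic from $w_n\Lambda^-$ to $w_n'\Lambda^+$ passes within bounded distance of
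$$w_no,\ \dots,\ w_1o,\ o,\ w_1'o,\ \dots,\ w_n'o.$$
By (3.1), advancing $t$ places in this list takes time at least $t-C$.

For each such tile choose $\xi_0\in w_n\Lambda^-$ and $\eta_0\in w_n'\Lambda^+$. Put $\zeta^+=w_n^{-1}\eta_0\in\Lambda^+$ and $\zeta^-=w_n'^{-1}\xi_0\in\Lambda^-$, and define
$$p(z)=w_n\iota_{\zeta^+}(z),\qquad p'(z')=w_n'\iota_{\zeta^-}(z'),\qquad E_n(z,z')=d(p(z),p'(z')).$$
For large $n$ the functions $E_n$ are uniformly smooth on $\mathbb B^2$, by Lemma 5.

Write $\xi=\xi(x)$ and $\eta=\eta(y)$, and put $z_n=q_{\zeta^+}(w_n^{-1}\xi)$ and $z_n'=q_{\zeta^-}(w_n'^{-1}\eta)$. Given $T_n$, the pair $(z_n,z_n')$ has the law of the pair $(q,q')$ of §4. Also, $p(z_n)$ lies on the geodesic $(\xi,\eta_0)$, and $p'(z_n')$ lies on $(\xi_0,\eta)$.

Fix $R_1$ so large that $p(\mathbb B)\subset B(w_no,R_1)$ and every ray from $p(\mathbb B)$ to $w_n'\Lambda^+$ meets $B(w_n'o,R_1)$, and symmetrically. Let $\overline M_n$ and $\underline M_n$ be the supremum and infimum of $M$ on the product of these two balls.

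**Step 1. The quadratic approximation.** With $p=p(z_n)$ and $p'=p'(z_n')$,
$$\beta_\xi(p)+d(p,p')+\beta_\eta(p')-\tau(\xi,\eta)=2(\xi|\eta)_p+2(p|\eta)_{p'}.$$
The exterior angle at $p$ between $\xi$ and $\eta$ equals $\angle_p(\eta_0,\eta)$. It is at most $2R_1\overline M_n$, since both rays meet $B(w_n'o,R_1)$. The exterior angle at $p'$ between $p$ and $\eta$ equals $\angle_{p'}(p,\xi_0)$, and has the same bound.

By comparison with $\mathbb H^2$, a Gromov product with exterior angle $\theta$ is at most $-\log\cos(\theta/2)$. Hence
$$\tau(\xi,\eta)=\beta_\xi(p)+\beta_\eta(p')+E_n(z_n,z_n')+O(\overline M_n^{\,2}).\tag{6.2}$$
Given $T_n$, the first term on the right depends only on $x$, and the second only on $y$.

The same angle bound shows that every segment $[p(z),p'(z')]$ is almost orthogonal to both horospheres. So $\|\partial\partial'E_n\|\ge c\,\underline M_n$ on $\mathbb B^2$.

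**Step 2. For each $\epsilon>0$, w.h.p. $\overline M_{n-1}\le e^{\epsilon n}\underline M_n$.**

Take $\kappa>0$ small, with $4aC_1\kappa<\epsilon$. Put $t=\lfloor\kappa n\rfloor$ and $n'=n-t$. W.h.p. $\ell_{n'}\le2C_1n$ and $\ell_n-\ell_{n'}\le2C_1t$.

Work in the coordinates of $T_{n'}$. Let $G(z,z')$ be the squared Hilbert–Schmidt norm of the mixed Hessian of the distance at $(p(z),p'(z'))$. This function is uniformly smooth and comparable to $M^2$, and it is at least $e^{-Cn}$ by (6.1). By Lemma 7, w.h.p. it is within a factor $2$ of $G_0=G(z_{n'},z_{n'}')$ on the $e^{-\kappa n/2}$-ball about $(z_{n'},z_{n'}')$.

Consider any segment joining the two balls of $T_{n-1}$, or those of $T_n$. By exponential convergence, it crosses the two horospheres of $T_{n'}$ at coordinates within $Ce^{-t}$ of $(z_{n'},z_{n'}')$. So (6.1) gives
$$\overline M_{n-1}\le C\sqrt{G_0},\qquad \underline M_n\ge c\,e^{-4aC_1t}\sqrt{G_0}.$$
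This proves the assertion.

**Step 3. Stopping.** Let $n_1=\lceil\kappa'\log b\rceil$ with $\kappa'>0$ small. Stop at the first $n\ge n_1$ with $\overline M_n\le b^{-2/3}$. By (6.1), $n\le\log b$. The stopped tiles partition the space.

By (3.2) and (6.1), $n>n_1$ outside probability $Cb^{-c}$. Apply Step 2 with $\epsilon=1/12$ at all times between $n_1$ and $\log b$. Outside stopped tiles of total probability $Cb^{-c}$, we obtain
$$b^{-3/4}\le\underline M_n\le\overline M_n\le b^{-2/3}.$$
On each of the remaining tiles, the error in (6.2), multiplied by $b$, is $O(b^{-1/3})$. Proposition 8 applies to $E_n$ conditionally on the tile. Summing over the tiles finishes the proof. ∎

## 7. SPR implies exponential mixing

On $\operatorname{Lip}(\Lambda^+)$ define
$$P_s\varphi(\eta)=\sum_g\mathsf p(g)e^{-s\sigma(g,\eta)}\varphi(g\eta).$$
By (2.2), for a word $w$, $\xi\in\Lambda^-$ and $\eta\in\Lambda^+$,
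$$\sigma(w,\eta)=\sigma(w^{-1},\xi)+\tau(w^{-1}\xi,\eta)-\tau(\xi,w\eta).\tag{7.1}$$
Thus the functions $\sigma(w,\cdot)$ are uniformly Lipschitz. By the exponential moment, $P_s$ is holomorphic on a half-plane $\Re s>-c$. Moreover,
$$\|P_{ib}^n\varphi\|_\infty\le\|\varphi\|_\infty,\qquad\operatorname{Lip}(P_{ib}^n\varphi)\le e^{-n}\operatorname{Lip}\varphi+C|b|\,\|\varphi\|_\infty.\tag{7.2}$$

**Proposition 10.** *On some strip $|\Re s|\le c$, the operator $(1-P_s)^{-1}$ is holomorphic except for a simple pole at $0$. Its residue is a multiple of $\varphi\mapsto\int\varphi\,d\lambda$. Its norm is at most $|s|^C$ for large $|s|$.*

*Proof.* Let $|b|$ be large. Put $n=\lceil2\log|b|\rceil$ and $\|\varphi\|_b=\|\varphi\|_\infty+\operatorname{Lip}\varphi/|b|$, and suppose $\|\varphi\|_b\le1$.

With $w=x_n\cdots x_1$ we have $P_{ib}^n\varphi(\eta)=\mathbb E\,e^{-ib\sigma(w,\eta)}\varphi(w\eta)$. Use (7.1) with $\xi=w\xi(x)\in\Lambda^-$, and replace $w\eta$ by $w\eta_*$ for a fixed $\eta_*\in\Lambda^+$. This gives
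$$P_{ib}^n\varphi(\eta)=\mathbb E\,u(x)e^{-ib\tau(\xi(x),\eta)}+O(|b|e^{-n}),\qquad|u|\le1.$$
By Proposition 9, $\|P_{ib}^n\varphi\|_{L^1(\lambda)}\le C|b|^{-c}$.

By stationarity, $\|P_0^n\varphi'-\int\varphi'\,d\lambda\|_\infty\le e^{-n}\operatorname{Lip}\varphi'$ for every $\varphi'$. Hence $|P_{ib}^{2n}\varphi|\le P_0^n|P_{ib}^n\varphi|\le C|b|^{-c}$. Then (7.2) gives $\|P_{ib}^{3n}\|_b\le C|b|^{-c}$.

On a disc of small fixed radius about $ib$ we have $\|P_s\|_b\le C$. The subharmonic function $\log\|P_s^{3n}\|_b$ is at most $C\log|b|$ on this disc. By the argument just given, it is at most $-c\log|b|$ on the vertical diameter. The two-constants theorem gives $\|P_s^{3n}\|_b\le1/2$ on a smaller disc of fixed radius. This proves the polynomial bound.

Now let $b\neq0$ be arbitrary. By (7.2) and Hennion's theorem [He], the essential spectral radius of $P_{ib}$ is at most $e^{-1}$. So $1-P_{ib}$ is invertible unless $P_{ib}\varphi=\varphi$ for some $\varphi\neq0$.

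In that case $|\varphi|\le P_0^n|\varphi|\to\int|\varphi|\,d\lambda$, so $|\varphi|$ is constant. It follows that $e^{-ib\sigma(g,\cdot)}\varphi\circ g=\varphi$ for every letter $g$. Thus $P_{ikb}\varphi^k=\varphi^k$ for all $k\ge1$, which is impossible for large $k$.

Finally, $P_0$ has a spectral gap. Near $0$, the leading eigenvalue of $P_s$ is $1-\bar\sigma s+O(s^2)$, where $\bar\sigma=\sum\mathsf p(g)\int\sigma(g,\cdot)\,d\lambda>0$. This gives the pole and its residue. ∎

**Proof of (1)⇒(2) in Theorem A.** Let $\|f_1\|_\alpha,\|f_2\|_\alpha\le1$, and let $v_\eta\in T^1_oX$ point towards $\eta$. If $v=(\xi,\eta,r)$ is based in $\bar B(o,R)$, exponential convergence gives
$$|f_2(\phi_tv)-f_2(\phi_{t+r}v_\eta)|\le C\min(1,e^{\alpha(CR-t)}).\tag{7.3}$$

*A renewal equation.* Put $U(t,\eta)=1_{t\ge0}\,f_2(\phi_tv_\eta)$. The difference
$$U(t,g\eta)-U(t-\sigma(g,\eta),\eta)$$
vanishes for $t<0$. By (7.3) applied to $g^{-1}v_{g\eta}$, its modulus is at most $C\min(1,e^{\alpha(C|g|-t)})$.

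Let $I_s(\varphi)$ be the Laplace transform of $t\mapsto\int\varphi\,U(t,\cdot)\,d\lambda$. Proposition 3 gives, for $\Re s>0$,
$$I_s(\varphi)=I_s(P_s\varphi)+J_s(\varphi),$$
where $J_s$ is the contribution of the difference above. By the exponential moment, $J_s$ is holomorphic on a half-plane $\Re s>-c$, and $|J_s(\varphi)|\le C\|\varphi\|_\infty$ there.

Thus $I_s(\varphi)=J_s((1-P_s)^{-1}\varphi)$ continues across the imaginary axis with polynomial growth. Its only pole is at $0$, with residue $\mathcal L\int\varphi\,d\lambda$, where $\mathcal L=O(1)$ depends only on $f_2$.

Convolve in $t$ with a smooth bump of width $e^{-\kappa t}$, for small $\kappa$, and shift the contour in the inversion formula. Since $U$ is Hölder in $t\ge0$, we obtain
$$\int\varphi(\eta)f_2(\phi_tv_\eta)\,d\lambda(\eta)=\mathcal L\int\varphi\,d\lambda+O(e^{-ct}\|\varphi\|_{\rm Lip}).\tag{7.4}$$
By approximation, this also holds for Hölder $\varphi$, with a smaller $c$.

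*Passing to $m$.* Take a $1$-Lipschitz cutoff $\chi_0$ equal to $1$ on $B(o,R)$ and supported in $\bar B(o,R+1)$. Put
$$\chi_R=\frac{\chi_0}{\max(1,\sum_\gamma\chi_0\circ\gamma)},\qquad\bar\chi_R=\sum_\gamma\chi_R\circ\gamma .$$
Then $\operatorname{Lip}\chi_R\le Ce^{CR}$, $0\le\bar\chi_R\le1$, and $\bar\chi_R=1$ on $N_R$.

The sets $\gamma U^+$, $\gamma\in\Sigma$, cover $\partial X$. Split the function $\chi_Rf_1$ on $T^1X$ by a subordinate Lipschitz partition of unity in $\eta$, and translate each piece by $\gamma^{-1}$. On the translated pieces $\psi(\eta)\ge c$. Apply (7.3), and then (7.4) for each fixed $(\xi,r)$. By (P1) and Lemma 1(a),
$$\int f_1\cdot f_2\circ\phi_t\,dm=\mathcal L\int f_1\,dm+O(e^{CR-ct}+e^{-cR}).$$
Take $R$ to be a small multiple of $t$. The choice $f_1=1$ shows that $\mathcal L=\int f_2\,dm$. ∎

## 8. Exponential mixing implies SPR

The implication (2)⇒(3) is trivial. The implication (3)⇒(1) is an analogue of Kendall's renewal theorem, and does not use thickness. We use the following criterion [GST]: when $m$ exists, $F$ is SPR if, for some compact $K\subset N$ whose interior meets a closed geodesic, the vectors that avoid $K$ for a time $T$ have measure $O(e^{-cT})$.

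**Proof of (3)⇒(1).** Choose a small Hopf box $O^-\times O^+\times(r_1,r_2)$ of positive measure that embeds in $T^1N$. Take a Lipschitz function $0\le V\le1$, compactly supported in the box, with $\bar V=\int V\,dm>0$. For $0<\epsilon\le1$ put
$$G_s=\exp\Big(-\epsilon\int_0^sV\circ\phi_{-t}\,dt\Big),\qquad Z(s)=\int G_s\,dm.$$
We claim that, uniformly in $s$ and $\epsilon$,
$$\Big|\int VG_s\,(V\circ\phi_t-\bar V)\,dm\Big|\le Ce^{-ct}Z(s).\tag{8.1}$$

On each plaque $\{\xi\}\times O^+\times(r_1,r_2)$, the function $\log G_s$ has bounded Hölder seminorm, by backward convergence of the orbits. Let $z_\xi$ be the supremum of $G_s$ on the plaque. Then $\int_{O^-}z_\xi\,d\check\nu\le CZ(s)$, and $\varphi_\xi=(VG_s\Theta)(\xi,\cdot,\cdot)$ has Hölder norm at most $Cz_\xi$.

Fix a Lipschitz function $\omega$ supported in $O^-$ with $\int\omega\,d\check\nu=1$. Apply (3) to $f_2=V$ and
$$f_1(\xi',\eta,r)=\omega(\xi')\varphi_\xi(\eta,r)/\Theta(\xi',\eta).$$
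Replacing $\xi'$ by $\xi$ changes $V\circ\phi_t$ by $O(e^{-t})$. Hence
$$\Big|\int\varphi_\xi(\eta,r)\big(V(\phi_t(\xi,\eta,r))-\bar V\big)\,d\nu\,dr\Big|\le Ce^{-ct}z_\xi .$$
Integrating over $\xi$ proves (8.1).

Now $G_T\circ\phi_T=1-\epsilon\int_0^T(VG_s)\circ\phi_s\,ds$, so $Z'(T)=-\epsilon\int VG_T\,dm$. Multiply the first identity by $V\circ\phi_T-\bar V$ and integrate. By (8.1),
$$\big|Z'(T)/\epsilon+\bar VZ(T)\big|\le C\epsilon\int_0^Te^{-c(T-s)}Z(s)\,ds.$$
Since $Z(s)\le e^{\epsilon(T-s)}Z(T)$, the right side is at most $\bar VZ(T)/2$ for small $\epsilon$. Therefore $Z(T)\le e^{-\epsilon\bar VT/2}$.

The vectors that avoid the support of $V$ for a time $T$ have measure at most $Z(T)$. The criterion applies, and Theorem A is proved. ∎

## 9. Counting

**Proof of Theorem B.** We make the argument of Margulis and Roblin [Ro] quantitative. Here $W(\gamma)=e^{-h|\gamma|}$, $\check\nu=\nu$ and $\Theta=e^{-h\tau}$. By (P3), $\#\{\gamma:|\gamma|\le t\}\le Ce^{ht}$.

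*Orbit points.* We first show that, for Lipschitz $\Psi$ on $(\partial X)^2\times\mathbb R$ supported in $|r|\le2$,
$$\sum_\gamma e^{-h|\gamma|}\Psi(\gamma^-,\gamma^+,|\gamma|-t)=\int\Psi\,d\nu\,d\nu\,dr+O(e^{-ct}\|\Psi\|_{\rm Lip}).\tag{9.1}$$

Fix a Lipschitz function $\omega(\xi,\eta)$, supported off the diagonal, with $\int\omega(\xi,\eta)\,d\nu(\xi)=1$ for all $\eta$. For Lipschitz $A_1,A_2$ on $\partial X\times\mathbb R$, of norm at most $1$ and supported in $|r|\le3$, put
$$f_1=A_1(\eta,r)\,\omega(\xi,\eta)/\Theta,\qquad f_2=A_2(\xi,r+\tau(\xi,\eta))\,\omega(\eta,\xi)/\Theta .$$
Theorem A, applied to the projections of these functions to $T^1N$, gives
$$\sum_\gamma\int f_1\cdot f_2\circ\gamma^{-1}\phi_t\,d\tilde m=\int A_1\,d\nu\,dr\int A_2\,d\nu\,dr+O(e^{-ct}).$$

In a nonzero term, $|\gamma|=t+O(1)$. Substitute $\eta=\gamma\eta'$, so that $d\nu(\eta)=e^{-h\sigma(\gamma,\eta')}d\nu(\eta')$. By (2.1), up to errors $O(e^{-t})$ we have
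$$\eta=\gamma^+,\qquad\gamma^{-1}\xi=\gamma^-,\qquad\sigma(\gamma,\eta')=|\gamma|+\tau(\gamma^{-1}\xi,\eta').$$
So the term equals
$$e^{-h|\gamma|}\Big(\int A_1(\gamma^+,r)A_2(\gamma^-,r+t-|\gamma|)\,dr+O(e^{-t})\Big).$$

Taking $A_2$ to be an approximate identity in $r$ proves (9.1) for product functions. The general case follows from Lipschitz partitions of unity at scale $e^{-\kappa t}$, with $\kappa$ small. These have at most $Ce^{C\kappa t}$ elements, by the lower curvature bound. Hölder $\Psi$ are then allowed by approximation.

Approximate $e^{hr}1_{[-1,0]}(r)$ from above and below in (9.1), and sum over unit intervals. This gives the first formula of the theorem, with $c_o=\|\nu\|^2/h$.

*Closed geodesics.* We may assume $f\ge0$ and $\|f\|_\alpha\le1$. Let $R=\kappa T$ with $\kappa$ small, and let $t\in[T/2,T]$. Put $\mathcal I(\xi,\eta)=\int(\chi_Rf)(\xi,\eta,r)\,dr$.

Suppose $|\gamma|\ge t-2$, and that either $\varrho(\gamma^-,\gamma^+)\ge e^{-R-1}$ or $\gamma$ has an axis meeting $\bar B(o,R+1)$. By (2.1) and (2.2), $\gamma$ is loxodromic. Up to errors $O(e^{CR-t})$, its fixed points are $\gamma^\pm$ and its translation length is $|\gamma|+\tau(\gamma^-,\gamma^+)$.

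Apply (9.1) to $\Psi=\Theta\,\mathcal I\,\vartheta(r+\tau)$, cut into $O(R)$ pieces of bounded support in $r$. Here $\vartheta$ approximates $e^{hr}1_{[-1,0]}(r)$ from above or below. Summing $\mathcal I$ over the lifts of a closed geodesic $\mathfrak c$ gives $\int_{\mathfrak c}\bar\chi_Rf$. Nonprimitive elements and lengths below $T/2$ contribute $O(Te^{CR+hT/2})$. Summing over unit intervals, we obtain
$$\sum_{\operatorname{length}(\mathfrak c)\le T}\ \int_{\mathfrak c}\bar\chi_Rf=\frac{e^{hT}}h\int\bar\chi_Rf\,dm+O(e^{CR+(h-c)T}).\tag{9.2}$$

*Removing the cutoff.* Assume $N_{R_0+1}\subset K\subset N_R$. We need two estimates for closed geodesics of length at most $T$.

First consider those that meet $N_{R+1}$ but miss $N_{R_0+1}$. Represent such a geodesic by an element $\gamma$ whose axis meets $\bar B(o,R+1)$. The segment $[o,\gamma o]$ avoids $\Gamma\bar B(o,R_0)$ except within $CR$ of its ends. So $\gamma=\gamma_1g\gamma_2$, with $|\gamma_i|\le CR$, $g\in\Gamma_{R_0}$ and $|g|\le T+CR$. By (2.3), there are at most $Ce^{CR+(h-c)T}$ such geodesics.

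Next consider those that meet $N_{R_0+1}$. An excursion from this set that leaves $N_R$ lifts to a segment from $\bar B(o,R_0+1)$ to $\bar B(go,R_0+1)$, with $g\in\Gamma_{R_0+1}$ and $|g|\ge R-C$. The primitive element translating along this lift determines the excursion. It has the form $g\gamma'$ with $|\gamma'|\le T-|g|+C$. So the total time these geodesics spend outside $N_R$ is at most
$$C\sum_{g\in\Gamma_{R_0+1},\ |g|\ge R-C}(1+|g|)\,e^{h(T-|g|)}\le Ce^{hT-cR}.$$

These two estimates, Lemma 1(a) and (9.2) give the second formula when $\kappa$ is small. The third follows from the case $f=1$ by partial summation. ∎

**Proof of Corollary C.** If $\Lambda=\partial X$, thickness is clear. If $\dim X=2$, hypersurfaces of horocycles are discrete, while $\Lambda$ is perfect.

Let $X$ be symmetric. The smallest $\Gamma$-invariant totally geodesic subspace carries the nonwandering set, and $\Gamma$ acts on it with Zariski dense image. Passing to this subspace changes neither the invariant probability measures nor the SPR property. Section 9 uses only SPR and exponential mixing. So it suffices to prove thickness when $\Gamma$ is Zariski dense.

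Suppose an open piece of $\Lambda$ lies in $\{G=0\}$, with $G\in C^2$ and $dG\ne0$. Choose a loxodromic $g$ whose attracting point lies in this piece. In the nilpotent group coordinates on the complement of its repelling point, $g$ is a rotation composed with the dilation $(z_1,z_2)\mapsto(\theta z_1,\theta^2z_2)$, where $0<\theta<1$.

Along a subsequence, either $\theta^{-n}G\circ g^n$ or $\theta^{-2n}G\circ g^n$ converges to a nonzero polynomial. This polynomial vanishes on $\Lambda$ in these coordinates, which contradicts Zariski density. ∎
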